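\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\theoremstyle{remark}
\newtheorem{Rema}[Theo]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb R)}
\newcommand{\KZ}{\mathrm{KZ}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\mm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Spectral gap of the Kontsevich--Zorich cocycle]{A cubic bound for the spectral gap of the Kontsevich--Zorich cocycle}
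\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A long straight trajectory on a translation surface follows an asymptotic cycle in homology. Its deviation from that cycle is governed by the second Lyapunov exponent of the Kontsevich--Zorich cocycle. This paper bounds that exponent in terms of the genus alone.

\subsection{Motivation and results}
Let $(X,\omega)$ be a translation surface of area one and genus $g\geq 2$. Let $H^1_0(X)\subset H^1(X,\RR)$ be the orthogonal, for the intersection form, of the plane spanned by $\re\omega$ and $\im\omega$. Put $a_t=\mathrm{diag}(e^t,e^{-t})$. The affine map $X\to a_tX$ induces a linear map
\[
\KZ_t(X):H^1_0(X)\longrightarrow H^1_0(a_tX),
\]
and we write $\|\KZ_t(X)\|$ for its norm with respect to the Hodge norms. For an ergodic $\SL$-invariant probability measure $\mu$, the top Lyapunov exponent of $\KZ_t$ is denoted by $\lambda_2(\mu)$. Typical trajectories of length $T$ deviate from their asymptotic cycle by about $T^{\lambda_2}$, see \cite{Zor97,For02}.

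Forni \cite{For02} proved that $\lambda_2(\mu)<1$. How close to $1$ can it be in genus $g$? That is, what is the size of
\[
\varepsilon(g):=\inf_\mu\,\bigl(1-\lambda_2(\mu)\bigr),
\]
where $\mu$ runs over the ergodic $\SL$-invariant probability measures on all strata of genus $g$? Our main result gives a lower bound, and it holds at every finite time.

\begin{Theo}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every $\SL$-invariant probability measure $\mu$ on a stratum of area one translation surfaces of genus $g\geq2$, and every $t\geq0$,
\[
\int\|\KZ_t(X)\|^2\,d\mu(X)\leq 10\,g\;e^{2(1-c/g^3)t}.
\]
In particular, if $\mu$ is ergodic, then $\lambda_2(\mu)\leq 1-c/g^{3}$.
\end{Theo}

\subsection{Context and history}
Forni's proof gives $\lambda_2(\mu)\leq\int\Lambda^+d\mu$, where $\Lambda^+<1$ is a continuous function on the stratum \cite[Corollary 2.2]{For02}. Athreya and Forni \cite{AF08} combined it with recurrence estimates to get a power saving for ergodic averages on every surface, in almost every direction. The positivity of $\varepsilon(g)$ also follows from the compactness of the set of ergodic measures \cite{EMM15} and the continuity of the exponents \cite{BEW20}. This argument gives no value.

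Pointwise estimates in terms of the shortest saddle connection were obtained by Frankel \cite{Fra20}; see also Kahn and Wright \cite{KW22}. To integrate such estimates one needs quantitative recurrence. The method of Eskin and Masur \cite{EM01} proceeds by induction on complexes of saddle connections, and it leads to constants which are exponential in the genus, as discussed by Dozier \cite[\S5]{Doz19}. We know of no published polynomial lower bound for $\varepsilon(g)$. Our proof uses no lower bound on the shortest saddle connection, and no classification of invariant measures.

In the opposite direction, $\lambda_2$ tends to $1$ along the hyperelliptic components, by work of Yu \cite{Yu18} and of Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ18}. The Teichm\"uller curve of the double regular $(2g+1)$-gon has $\lambda_2=\frac{2g-3}{2g-1}$, by Bouw and M\"oller \cite{BM10}. Hence the decay of $\varepsilon(g)$ is polynomial.

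\begin{Cor}\label{cor:main}
For every $g\geq2$,
\[
\frac{c}{g^3}\leq\varepsilon(g)\leq\frac{2}{2g-1}.
\]
Moreover, for every translation surface of genus $g$ and almost every direction, the second Lyapunov exponent along the corresponding Teichm\"uller ray is at most $1-c/g^3$.
\end{Cor}

The last assertion uses the theorem of Chaika and Eskin \cite[Theorem 1.2]{CE15}: for every surface and almost every direction, the exponents along the ray exist and are those of the affine measure on the orbit closure.

\begin{Rema}
We do not determine the exact order of $\varepsilon(g)$, and we do not claim that the exponent $3$ is optimal.
\end{Rema}

\subsection{A spectral gap for surfaces with a marked point}
Theorem~\ref{thm:main} comes from a statement about functions of a pair $(X,x)$ with $x\in X$. The group $\SL$ acts on such pairs, and we denote by $\cL\geq0$ the Laplacian along its orbits. Precise definitions, including that of a family, are in \S\ref{sec:background}. Write $2\pi n$ for the sum of the cone angles, so that $n\leq4g-4$.

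\begin{Theo}\label{thm:gap}
There is an absolute constant $c_0\in(0,1]$ such that the following holds for every family of translation surfaces. On rotation invariant $L^2$ functions with mean zero on each surface, the spectrum of $\cL$ is contained in $[c_0n^{-3},\infty)$.
\end{Theo}

For tori, the analogous statement comes from the relative property (T) of $(\SL\ltimes\RR^2,\RR^2)$; see Burger \cite{Bur91} for an effective form. For each affine measure, a spectral gap was proved by Avila and Gou\"ezel \cite{AG13}, with no explicit value. Judge and Southerland \cite{JS26} apply it to affine maps of translation surfaces. Theorem~\ref{thm:gap} is explicit and uniform, but it says nothing about functions which are constant on each surface.

\subsection{Organization of the paper}
Section~\ref{sec:background} fixes the notation, and \S\ref{sec:transfer} deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:gap}. In \S\ref{sec:bochner} we show that smoothing along the surfaces does not destroy almost invariance. In \S\ref{sec:normal} we put an almost invariant function into a normal form $u$.

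The two main steps come next. In \S\ref{sec:osc} we smooth $u$ into a function $\psi$ which is nearly constant on each surface, so that the flat Laplacian of $\psi$ is correlated with $u$. In \S\ref{sec:proof} we follow the difference of the values of $\psi$ at two points along an orbit. The flat Laplacian forces this difference to fluctuate, while almost invariance limits its fluctuations. Comparing the two estimates proves Theorem~\ref{thm:gap}.

\section{Background}\label{sec:background}

\subsection{Preliminaries}
The symbol $\lesssim$ denotes an inequality up to an absolute constant. A subscript indicates a further dependence.

Let $X$ be a translation surface of area one, let $\Sigma$ be its set of singularities, and let $d(x)$ be the distance from $x$ to $\Sigma$. Then $n=2g-2+\#\Sigma$ and
\begin{equation}\label{eq:area}
\area\{d\leq r\}\leq\pi nr^2 .
\end{equation}
A cylinder $C$ is always maximal. It has circumference $w_C$, height $h_C$ and modulus $m_C=h_C/w_C$. If $C$ crosses $C'$, then $w_C\geq h_{C'}$ and $w_{C'}\geq h_C$. So the cylinders of modulus greater than $1$ are disjoint, and there are at most $n$ of them.

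The \emph{Voronoi graph} is the set of points with at least two shortest paths to $\Sigma$. It is connected, and its edges are dual to saddle connections with disjoint interiors \cite[\S4]{MS91}. In particular it has at most $3n$ edges. We let $L=L(X)$ be its total length in the metric $|\omega|/d$.

For $v\in\CC$, the point $x+v$ is defined by the straight line flow for almost every $x$, and $\tau_vf(x)=f(x+v)$ is unitary on $L^2(X)$. Fix a smooth radial probability density $b$ supported in $\{1/2<|v|<1\}$. Put $b_r(v)=r^{-2}b(v/r)$ and $T_r=\int b_r(v)\tau_v\,dv$. This is a self-adjoint contraction, and
\begin{equation}\label{eq:T}
\|f-T_rf\|_{L^2}\leq r\|\nabla f\|_{L^2}\qquad\text{for } f\in W^{1,2}(X).
\end{equation}

\subsection{Families of surfaces}
A \emph{family} is a standard probability space $(Y,\nu)$ with a measure preserving action of $\SL$, together with area one surfaces $X_y$ in a fixed stratum and affine homeomorphisms $\gamma:X_y\to X_{\gamma y}$ of derivative $\gamma$. These data are measurable and compatible with composition. Every invariant probability measure on a stratum gives a family, after lifting it to the finite cover defined by a level three structure.

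The total space $\cX=\{(y,x):x\in X_y\}$ carries the invariant probability measure $\nu\otimes\area$, denoted by $|\cdot|$. We write $\|f\|$ and $\la f,f'\ra$ for the norm and inner product of $L^2(\cX)$, and $\|f\|_y$ for the norm of $L^2(X_y)$. Functions on $Y$ are regarded as functions on $\cX$. The mean of $f$ on $X_y$ is $[f](y)$, and
\[
\Var f=\|f-[f]\|^2=\frac12\int_Y\iint_{X_y\times X_y}|f(x)-f(x')|^2 .
\]
The fibre square $\cX\times_Y\cX$ is itself the total space of a family, with base $\cX$.

\subsection{The two Laplacians}
A matrix $\xi\in\mathfrak{sl}_2(\RR)$ acts on functions by $\xi f=\frac{d}{ds}f\circ e^{s\xi}|_{s=0}$. Put
\[
U=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
V=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
W=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
As operators they satisfy $UV-VU=2W$. With $E=U-iV$ and $\bar E=U+iV$, we have
\begin{equation}\label{eq:EE}
E^*=-\bar E,\qquad E\bar E-\bar EE=4iW .
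\end{equation}
On rotation invariant functions, $\cL=-U^2-V^2=-E\bar E$ is self-adjoint, with quadratic form $\|Ef\|^2$. Let $\cD$ be the space of real, rotation invariant functions in the domain of this form. For $f\in\cD$ we have $|Ef|^2=(Uf)^2+(Vf)^2$, and the chain rule holds for Lipschitz functions of $f$. Also, $\beta(y)=\|f\|_y$ belongs to $\cD$ and $|E\beta|\leq\|Ef\|_y$.

Let $\cW$ be the Hilbert space of those $f\in L^2(\cX)$ whose gradient $\nabla f=(\partial_1f,\partial_2f)$ along the fibres is in $L^2(\cX)$. The flat Laplacian $\Delta=-\partial_1^2-\partial_2^2$ is the operator of the form $\|\nabla f\|^2$ on $\cW$. Put $D=\partial_1-i\partial_2$ and $\bar D=\partial_1+i\partial_2$. The fibres are closed, so $\int_{X_y}df\wedge d\bar f=0$. This gives
\begin{equation}\label{eq:stokes}
\|Df\|=\|\bar Df\|=\|\nabla f\|\qquad\text{for complex }f\in\cW .
\end{equation}
Since $\nabla(f\circ\gamma)=\gamma^{T}(\nabla f)\circ\gamma$, the group acts continuously on $\cW$, and $\gamma$ has norm at most $\|\gamma\|$. Differentiating this relation gives
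\begin{equation}\label{eq:comm}
DE=ED,\qquad \bar DE=E\bar D+2D,\qquad DW=WD+iD .
\end{equation}

\section{From the spectral gap to the cocycle}\label{sec:transfer}

The idea is to bound intersection numbers between classes on $X$ and on $a_tX$ by a single matrix coefficient. As in \cite{For02}, we represent classes by meromorphic functions.

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:gap}]
Let $\mathcal F_X\subset L^2(X)$ be the space of functions $f$ of mean zero such that $f\omega$ is holomorphic. Sending $f$ to the class of $\re(f\omega)$ is an isometry from $\mathcal F_X$ onto $H^1_0(X)$. Choose a real orthonormal basis $f_1,\dots,f_{2g-2}$ of $\mathcal F_X$, and set
\[
k_X(x,x')=\sum_j\re f_j(x)\,\re f_j(x').
\]
This function does not depend on the basis. It is rotation invariant and has mean zero in $x'$. It is the kernel of a contraction of rank at most $2g$, so $\|k_X\|^2_{L^2}\leq2g$.

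Identify the points of $X$ and $X'=a_tX$, so that $\omega'=e^t\re\omega+ie^{-t}\im\omega$. For unit vectors $f\in\mathcal F_X$ and $f'\in\mathcal F_{X'}$,
\[
\int\re(f\omega)\wedge\re(f'\omega')=e^t\int\im f\,\re f'-e^{-t}\int\re f\,\im f' .
\]
The supremum of the left side is $\|\KZ_t(X)\|$. Since $\im f=\re(-if)$, the Cauchy--Schwarz inequality gives
\[
\Bigl(\int\im f\,\re f'\Bigr)^2\leq\sum_{j,l}\Bigl(\int\re f_j\,\re f'_l\Bigr)^2=\iint k_Xk_{X'} .
\]
Viewing $k$ as a function on the fibre square, we obtain
\[
\int\|\KZ_t\|^2d\mu\leq2e^{2t}\la k\circ a_t,k\ra+2e^{-2t}.
\]

The coefficient $\la k\circ a_t,k\ra$ is the integral, against the spectral measure of $k$ for $\cL$, of the spherical functions
\[
\Phi_p(t)=\frac1{2\pi}\int_0^{2\pi}|a_t(\cos\theta,\sin\theta)|^{-p}\,d\theta .
\]
Here the eigenvalue is $p(2-p)$, and $p\in[0,1]$ or $\re p=1$. By Theorem~\ref{thm:gap}, applied to the family with base $\cX$, only parameters with $\re p\geq p_0:=c_0n^{-3}/2$ occur. For real $p$, the function $p\mapsto\Phi_p(t)$ is convex and symmetric about $1$. Hence
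\[
|\Phi_p(t)|\leq\Phi_{p_0}(t)\leq\frac{e^{-p_0t}}{2\pi}\int_0^{2\pi}|\cos\theta|^{-1/2}d\theta\leq2e^{-p_0t}.
\]
So $\int\|\KZ_t\|^2d\mu\leq10g\,e^{(2-p_0)t}$, and $n\leq4g$. The bound on $\lambda_2$ follows from Jensen's inequality.
\end{proof}

\section{Commutation of the two Laplacians}\label{sec:bochner}

The operators $\cL$ and $\Delta$ do not commute, but their symmetrized product is non-negative. This is a foliated form of the classical identity $\int dd^cf\wedge dd^cf=0$ on a compact complex surface. The mixed term of the complex Hessian is
\[
Qf:=\bar DEf-2Df=E\bar Df .
\]

\begin{Lem}\label{lem:bochner}
Let $f\in\cD$ be such that $f$ and $\cL f$ belong to $\cW$. Then $Ef\in\cW$ and $\la\nabla\cL f,\nabla f\ra=\|Qf\|^2$.
\end{Lem}

\begin{proof}
Suppose first that $f$ is a smooth vector for the action on $\cW$. Put $q=Qf$, so that $\bar q=\bar EDf$. By \eqref{eq:comm}, $WDf=-iDf$. Then \eqref{eq:EE} gives
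\[
\|EDf\|^2=\|q\|^2+4\|Df\|^2 .
\]
On the other hand, \eqref{eq:stokes} gives $\|EDf\|=\|\bar DEf\|=\|q+2Df\|$. Therefore $\re\la q,Df\ra=0$. Finally $D\cL f=-E(\bar q+2\bar Df)$, so
\[
\la\nabla\cL f,\nabla f\ra=\re\la D\cL f,Df\ra=\re\la\bar q+2\bar Df,\bar q\ra=\|q\|^2 .
\]

In general, convolve $f$ with smooth, compactly supported, bi-$\mathrm{SO}(2)$-invariant probability densities concentrating on $\mathrm{SO}(2)$. These convolutions commute with $\cL$. They give smooth vectors $f_j$ with $f_j\to f$ and $\cL f_j\to\cL f$ in $\cW$. The identity shows that $(Qf_j)$ is a Cauchy sequence. By \eqref{eq:stokes}, $(Ef_j)$ converges in $\cW$, and we pass to the limit.
\end{proof}

For $t,\ell>0$, the form $t\|Ef\|^2+\ell^2\|\nabla f\|^2$ is closed on $\cD\cap\cW$. It defines the resolvent $R_{t,\ell}=(1+t\cL+\ell^2\Delta)^{-1}$ on rotation invariant functions.

\begin{Prop}\label{prop:resolvent}
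Let $u\in\cD$ and $\psi=R_{t,\ell}u$. Then $\psi$ is in the domains of $\cL$ and $\Delta$, we have $E\psi\in\cW$, and
\begin{gather}
\|\psi\|^2+\ell^2\|\nabla\psi\|^2\leq\la u,\psi\ra\leq\|u\|^2,\label{eq:first}\\
\|E\psi\|^2+t\|\cL\psi\|^2+\ell^2\|Q\psi\|^2\leq\|Eu\|^2.\label{eq:second}
\end{gather}
If $0\leq u\leq1$ and $\|u\|_y^2\leq A$ for almost every $y$, then the same holds for $\psi$.
\end{Prop}

\begin{proof}
Testing the equation against $\psi$ gives \eqref{eq:first}.

The operator $J_s=(1+s\cL)^{-1}$ is the convolution with a bi-$\mathrm{SO}(2)$-invariant probability measure, namely the resolvent kernel of the hyperbolic plane. As $s\to0$, this measure concentrates on $\mathrm{SO}(2)$, and the integral of $\|\gamma\|^2$ stays bounded. So $\psi_s=J_s\psi$ belongs to $\cW$ for small $s$, and tends to $\psi$ there. The function $\cL\psi_s=(\psi-\psi_s)/s$ is in $\cD\cap\cW$, and Lemma~\ref{lem:bochner} gives
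\[
\la\nabla\psi,\nabla\cL\psi_s\ra=\|Q\psi_s\|^2+s\|\nabla\cL\psi_s\|^2 .
\]
Testing the equation against $\cL\psi_s$, we get
\[
\la\psi,\cL\psi_s\ra+t\la E\psi,E\cL\psi_s\ra+\ell^2\|Q\psi_s\|^2\leq\la u,\cL\psi_s\ra\leq\|Eu\|\,\la\psi,\cL\psi_s\ra^{1/2}.
\]
Thus the left side is at most $\|Eu\|^2$. Let $s\to0$. By the spectral theorem, the first two terms increase to $\|E\psi\|^2$ and $t\|\cL\psi\|^2$. The functions $E\psi_s$ are bounded in $\cW$ and converge weakly to $E\psi$. This proves \eqref{eq:second}. It also shows that $\ell^2\Delta\psi=u-\psi-t\cL\psi$ is in $L^2$.

Our form is a Dirichlet form which vanishes on constants, so $R=R_{t,\ell}$ is a symmetric Markov operator. It preserves the functions on $Y$, where it equals $J_t$. Hence it commutes with $f\mapsto[f]$. Therefore $0\leq\psi\leq1$, and $[\psi^2]\leq[R(u^2)]=R[u^2]\leq A$.
\end{proof}

\section{Almost invariant functions}\label{sec:normal}

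From now on we fix a family, a number $\delta>0$, and a non-zero $f\in\cD$ with
\[
[f]=0,\qquad\|Ef\|^2\leq\delta\|f\|^2 .
\]
Our goal is to show that $\delta\gtrsim n^{-3}$. We use a small parameter $\eta\in(0,1/100)$, which will be given an absolute value in \S\ref{sec:conclusion}. We may and do assume that $\delta n^3$ is as small as we wish in terms of $\eta$.

\subsection{Truncation}
We first single out one scale of values and one scale of areas. The argument is a two-step version of the dyadic truncation of Maz'ya \cite{Maz11}.

\begin{Lem}\label{lem:trunc}
There are $A\in(0,16]$ and $u\in\cD$ with $0\leq u\leq1$, $\|u\|_y^2\leq A$ and $\mm:=\Var u>0$, such that
\[
\|Eu\|^2\lesssim\delta\mm,\qquad|\{u>0\}|\lesssim\mm,\qquad A\,\nu\{y:\|u\|_y>0\}\lesssim\mm .
\]
\end{Lem}

\begin{proof}
For $j\in\mathbb Z$, put $f_j^\pm=\min((\pm f-2^j)_+,2^j)$. If an interval is cut at the points $\pm2^j$, one of the pieces has at least an eighth of its length. Hence $\|f\|^2\lesssim\sum\Var f_j^\pm$. Also
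\[
\sum\bigl(\delta^{-1}\|Ef_j^\pm\|^2+4^j|\{f_j^\pm>0\}|\bigr)\lesssim\|f\|^2 .
\]
So one of the functions $v=2^{-j}f_j^\pm$ satisfies $0\leq v\leq1$, $\Var v>0$ and
\[
\delta^{-1}\|Ev\|^2+|\{v>0\}|\lesssim\Var v .
\]

Let $\zeta:\RR\to[0,1]$ be a Lipschitz function, equal to $1$ on $[1,2]$ and to $0$ outside $(1/2,4)$. Put $u_i=v\,\zeta(2^{-i}\|v\|_y)$ and $Y_i=\{2^{i-1}<\|v\|_y<2^{i+2}\}$. Then $\|Eu_i\|_y\lesssim\one_{Y_i}\|Ev\|_y$, and each $y$ lies in at most three of the sets $Y_i$. Therefore
\[
\sum_i\bigl(\delta^{-1}\|Eu_i\|^2+|\{u_i>0\}|+4^i\nu(Y_i)\bigr)\lesssim\Var v\leq\sum_i\Var u_i .
\]
For a suitable $i\leq0$, we take $u=u_i$ and $A=4^{i+2}$.
\end{proof}

We keep $u$, $A$ and $\mm$ until the end of the paper. Note that $\|u\|^2\lesssim\mm$. Set
\[
t=\frac\eta\delta,\qquad r_0=\Bigl(\frac{\eta A}{n}\Bigr)^{1/2},\qquad r_1=\frac{\eta r_0}{20}.
\]
By \eqref{eq:area} and Lemma~\ref{lem:trunc}, the function $u$ has little mass near the singularities:
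\begin{equation}\label{eq:near}
\|u\one_{\{d\leq8r_0\}}\|^2\lesssim\eta\mm .
\end{equation}

\subsection{Regularity at small scale}
Next we show that $u$ is close to a function which varies slowly below the scale $r_1$. The proof is a local substitute for the Fourier argument which gives relative property (T) in \cite{Bur91}.

\begin{Lem}\label{lem:phi}
The function $\varphi=R_{t,r_1}u$ satisfies
\[
\|u-\varphi\|\lesssim\eta^{1/4}\sqrt\mm,\qquad r_1\|\nabla\varphi\|+r_1^2\|\Delta\varphi\|\lesssim\sqrt\mm .
\]
\end{Lem}

\begin{proof}
By \eqref{eq:second}, $t\|\cL\varphi\|\lesssim\sqrt{\eta\mm}$. The second estimate then follows from \eqref{eq:first} and the equation.

Put $u'=\chi(d/r_0)u$, where $\chi$ is a fixed Lipschitz cutoff, equal to $0$ on $[0,4]$ and to $1$ on $[8,\infty)$. Since $|Ed|\lesssim d$, estimate \eqref{eq:near} gives
\[
\|u-u'\|+\|Eu'\|\lesssim\sqrt{\eta\mm}.
\]
For $\kappa\in C_c^\infty(\CC)$, put $S_\kappa=\int\kappa(v)\tau_v\,dv$. Differentiating the relation $\tau_v(u'\circ\gamma)=(\tau_{\gamma v}u')\circ\gamma$, we find
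\begin{equation}\label{eq:beurling}
\int(S_\kappa Eu')\,u'+\int(S_\kappa u')\,Eu'=-\int(S_{E\kappa}u')\,u',
\qquad E\kappa=2\bar v\,\frac{\partial\kappa}{\partial v}.
\end{equation}
For $0<s<r_0$, choose
\[
\kappa(v)=\frac1{\pi\bar v^2}\int_{|w|\leq|v|}(b_s-b_{r_0})(w)\,dw .
\]
Then $E\kappa=2(b_s-b_{r_0})$, and $\kappa$ is supported in $\{|v|\leq r_0\}$. It is a difference of two averages of truncated Beurling kernels. So convolution with $\kappa$ is bounded on $L^2(\CC)$ by an absolute constant \cite[Chapter II]{Ste70}.

This bound transfers to functions $f_1,f_2$ supported in $\{d\geq4r_0\}$. Indeed, on each fibre,
\[
\int(S_\kappa f_1)f_2=\frac1{\pi r_0^2}\int_{d(z)\geq3r_0}\int_{|w|<r_0}\int\kappa(v)f_1(z+w+v)f_2(z+w)\,dv\,dw\,dz .
\]
The two inner integrals take place in a flat immersed disc of radius $2r_0$. The planar bound and the Cauchy--Schwarz inequality give $|\int(S_\kappa f_1)f_2|\lesssim\|f_1\|\|f_2\|$.

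Letting $s\to0$ in \eqref{eq:beurling}, we obtain
\[
\|u'-T_{r_0}u'\|^2\leq2\|u'\|^2-2\la T_{r_0}u',u'\ra\lesssim\|Eu'\|\|u'\|\lesssim\sqrt\eta\,\mm .
\]
The function $u''=T_{r_0}u'$ is locally a planar convolution, so $r_0\|\nabla u''\|\lesssim\sqrt\mm$. Since $\varphi=(1+r_1^2\Delta)^{-1}(u-t\cL\varphi)$, the spectral theorem for $\Delta$ gives
\[
\|u-\varphi\|\leq\|u-u''\|+r_1\|\nabla u''\|+t\|\cL\varphi\|\lesssim\eta^{1/4}\sqrt\mm .\qedhere
\]
\end{proof}

\section{Oscillation along a fibre}\label{sec:osc}

In this section we show that smoothing at the scale $\sqrt{nA}$ removes the variation of $u$ along the fibres.

\begin{Prop}\label{prop:flat}
There is $\Lambda\geq1$, depending only on $\eta$, such that for $\ell^2=\Lambda nA$ the function $\psi=R_{t,\ell}u$ satisfies
\[
\la\psi-[\psi],u\ra\lesssim\sqrt\eta\,\mm .
\]
\end{Prop}

The idea is to join two points by a chain of $O(n)$ discs along the Voronoi graph. The discs may be very small, but this does not matter, because the Dirichlet energy is conformally invariant. Long cylinders need a separate argument. (Estimates along paths through a thick-thin decomposition also appear in \cite{Fra20}.)

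\subsection{Chains of discs}
The \emph{core} of a cylinder $C$ is the open set of points of $C$ at height more than $w_C/\eta$ from both boundary circles. It is empty unless $m_C>2/\eta$. Let $\Theta$ be the set of points which lie in no core and satisfy $d\geq r_0$. For $\psi\in W^{1,2}(X)$, let $j_C=j_C(\psi)$ be the difference of the means of $\psi$ on the two boundary circles of $C$.

\begin{Lem}\label{lem:chain}
Let $\psi\in W^{1,2}(X)$ with $\int\psi^2\leq A$. For all $x,x'\in\Theta$,
\[
|T_{r_1}\psi(x)-T_{r_1}\psi(x')|\leq4\eta+\sum_{m_C>1}|j_C|+O_\eta\bigl(\sqrt{L+n}\;\|\nabla\psi\|_{L^2(X)}\bigr).
\]
\end{Lem}

\begin{proof}
Put $\rho=\eta d/20$. If $x\notin\Sigma$ lies in no core, then the flat disc $B(x,5\rho(x))$ is embedded. Otherwise $x$ would lie in a cylinder $C$ with $w_C\leq\eta d(x)/2$. Its height from either boundary would then be at least $d(x)-w_C/2>w_C/\eta$.

For such $x$, let $\psi^\sharp(x)$ be the mean of $\psi$ on $B_x=B(x,\rho(x))$. Call two such points $x,x'$ \emph{neighbours} if $B_x$ meets $B_{x'}$, or if both lie on the boundary of the core of one cylinder $C$. In the first case the radii are comparable and $B_{x'}\subset5B_x$. The Poincar\'e inequality gives
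\begin{equation}\label{eq:step1}
|\psi^\sharp(x)-\psi^\sharp(x')|\lesssim\|\nabla\psi\|_{L^2(5B_x)} .
\end{equation}
In the second case, apply the Poincar\'e and trace inequalities in the two subcylinders of height $2w_C/\eta$ adjacent to $\partial C$. This gives
\begin{equation}\label{eq:step2}
|\psi^\sharp(x)-\psi^\sharp(x')|\leq|j_C|+O_\eta\bigl(\|\nabla\psi\|_{L^2(C)}\bigr).
\end{equation}

Start from $x\in\Theta$ and move straight away from the nearest singularity. Stop at the first point $x_*$ of the Voronoi graph or of the boundary of a core. Consider the following discs: first those centred at $x$, with radius growing from $r_1$ to $\rho(x)$, then the discs $B_z$ as $z$ moves from $x$ to $x_*$. Their radii increase. Once the radius reaches $\sqrt A/\eta$, the mean of $\psi$ is at most $\eta$ in absolute value. Before that, $O_\eta(\log 2n)$ applications of the Poincar\'e inequality suffice. Hence
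\[
|T_{r_1}\psi(x)-\psi^\sharp(x_*)|\leq2\eta+O_\eta\bigl(\sqrt n\,\|\nabla\psi\|_{L^2(X)}\bigr).
\]
The same holds for $x'$ and the corresponding point $x'_*$.

Every non-empty core meets the Voronoi graph, at a point where $d$ is maximal along one of its closed geodesics. So $x_*$ and $x'_*$, or the cores which they bound, are joined by a simple path in the graph. Follow this path, and replace by a single step the part between the first entry into a core and the last exit from it. At most $n+1$ arcs remain, of total length at most $L$ for $|\omega|/d$. Thus $x_*$ and $x'_*$ are joined by a chain of $O_\eta(L+n)$ neighbours.

Take a shortest chain $(x_i)$. It uses each core at most once, and $B_{x_i}\cap B_{x_j}=\emptyset$ when $|i-j|\geq2$. The discs $5B_{x_i}$ containing a given point have comparable radii, so by an area count their number is bounded. We conclude by summing \eqref{eq:step1} and \eqref{eq:step2} and using the Cauchy--Schwarz inequality.
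\end{proof}

\subsection{Long cylinders and long Voronoi edges}
We use the unfolding behind the Siegel--Veech formula \cite{Vee98}. Consider the pairs $(y,e)$, where $e$ is a saddle connection or a cylinder of $X_y$. The product of $\nu$ with the counting measure is invariant. Let $\theta$ be the direction of $e$, and put
\[
\partial=-\cos2\theta\;U-\sin2\theta\;V .
\]
At time $s$, the flow of $\partial$ contracts the direction of $e$ by $e^{-s}$ and dilates the orthogonal direction by $e^s$. In particular $\partial m_C=2m_C$. Since $U\theta=-\sin2\theta$ and $V\theta=\cos2\theta$, the divergence of $\partial$ is $-2$. Therefore
\begin{equation}\label{eq:unfold}
\int_Y\sum_e(\partial F-2F)\,d\nu=0,
\end{equation}
whenever $F$ is absolutely continuous along almost every flow line and $F$, $\partial F$ are integrable. Note that $|\partial v|\leq|Ev|$ for $v\in\cD$.

\begin{Lem}\label{lem:tails}
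Let $N\geq2$ and $v,\beta\in\cD$, where $\beta$ is a function on $Y$. Then
\begin{align}
\int_Y\sum_{m_C>N}\int_Cv^2&\leq\frac2N\|v\|^2+\|v\|\|Ev\|,\label{eq:tail1}\\
\int_Y\beta^2\,\#\{C:m_C>N\}&\leq n\Bigl(\frac2N\|\beta\|^2+\|\beta\|\|E\beta\|\Bigr),\label{eq:tail2}\\
\int_Y\beta^2\min(L,N)&\leq12n\|\beta\|^2+3nN\|E\beta\|^2.\label{eq:tail3}
\end{align}
\end{Lem}

\begin{proof}
Let $\chi(m)$ be equal to $0$ on $[0,1]$, to $2(m-1)/N$ on $[1,2]$, to $m/N$ on $[2,N]$, and to $1$ on $[N,\infty)$. Then $\chi-m\chi'=\one_{\{m>N\}}-\frac2N\one_{\{1<m<2\}}$. Apply \eqref{eq:unfold} to $\chi(m_C)\int_Cv^2$ and to $\chi(m_C)\beta^2$. The cylinders involved are disjoint and at most $n$ in number, so we get \eqref{eq:tail1} and \eqref{eq:tail2}.

For a saddle connection $e$, let $L_e$ be the length for $|\omega|/d$ of the dual Voronoi edge, or $0$ if there is none. We claim that $|\partial L_e|\leq4$. Rescale so that $e=[-\frac12,\frac12]\subset\CC$. Let $\mathbb D_\tau$ be the open disc of centre $i\tau$ whose boundary contains the endpoints of $e$. Let $\tau_+$ be the supremum of the $\tau$ for which the part of $\mathbb D_\tau$ above $e$ immerses in $X\setminus\Sigma$ along $e$. Let $\tau_-$ be the corresponding infimum for the part below $e$. The dual edge exists exactly when $\tau_-<\tau_+$. It is then the segment $[i\tau_-,i\tau_+]$, on which $d^2=\tau^2+\frac14$. Thus
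\[
L_e=(\arsinh2\tau_+-\arsinh2\tau_-)_+ .
\]
In these coordinates the flow is $p+iq\mapsto p+ie^{2s}q$. The point $p+iq$ lies on the boundary of $\mathbb D_\tau$ for $\tau=(p^2+q^2-\frac14)/2q$. Along the flow, $\dot\tau=2(q-\tau)$, and $(q-\tau)^2\leq\tau^2+\frac14$. So $\arsinh2\tau$ is $2$-Lipschitz in $s$ for every point. The same follows for $\arsinh2\tau_\pm$, which proves the claim.

Apply \eqref{eq:unfold} to $F=\beta^2\min(L_e,N)$. We have
\[
\partial F\leq F+\one_{\{L_e>0\}}\bigl(N|E\beta|^2+4\beta^2\bigr).
\]
At most $3n$ of the $L_e$ are non-zero and $L=\sum L_e$, so \eqref{eq:tail3} follows.
\end{proof}

From now on $\beta(y)=\|u\|_y$. Thus $\beta^2\leq A$, $\|\beta\|^2\lesssim\mm$ and $\|E\beta\|^2\lesssim\delta\mm$. By \eqref{eq:area}, \eqref{eq:near} and \eqref{eq:tail1} with $N=2/\eta$,
\begin{equation}\label{eq:theta}
\|u\one_{\Theta^c}\|^2+\|\beta\one_{\Theta^c}\|^2\lesssim\eta\mm .
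\end{equation}

\begin{Lem}\label{lem:jumps}
If $\ell^2\geq nA$ and $\psi=R_{t,\ell}u$, then
\[
\int_Y\beta^2\min\Bigl(1,\sum_{m_C>1}|j_C(\psi)|\Bigr)\lesssim\eta\mm .
\]
\end{Lem}

\begin{proof}
We have $|j_C|\leq1$. Since $\psi$, $U\psi$ and $V\psi$ belong to $\cW$, the function $j_C$ is absolutely continuous along almost every flow line. Rotate $C$ to be horizontal. Then $j_C(\psi)=w_C^{-1}\int_C\partial_2\psi$ and $\partial j_C=-j_C(U\psi)$. Integrate the identity
\[
\im Q\psi=\partial_2U\psi-\partial_1V\psi+2\partial_2\psi
\]
over $C$. The middle term disappears, and we get
\[
|\partial j_C-2j_C|\leq\sqrt{m_C}\,\|Q\psi\|_{L^2(C)} .
\]

Put $N=\delta^{-1/2}$. Let $\chi(m)$ be the continuous function equal to $\log m$ on $[1,N]$, affine on $[N,2N]$, and zero outside $[1,2N]$. Apply \eqref{eq:unfold} to $\beta^2|j_C|\chi(m_C)$. We have $m\chi'=1$ on $(1,N)$ and $|m\chi'|\leq2\log N$ on $(N,2N)$. Hence
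\begin{multline*}
\int\beta^2\sum_{1<m_C\leq N}|j_C|\\
\lesssim\log N\,\Bigl(\int\beta^2\#\{m_C>N\}+n\|\beta\|\|E\beta\|+\sqrt{nN}\int\beta^2\|Q\psi\|_y\Bigr).
\end{multline*}
The first two terms in the bracket are $O(n\sqrt\delta\,\mm)$, by \eqref{eq:tail2}. For the third, \eqref{eq:second} gives
\[
\int\beta^2\|Q\psi\|_y\leq\sqrt A\,\|\beta\|\|Q\psi\|\lesssim\sqrt{\delta/n}\;\mm .
\]
The fibres with a cylinder of modulus greater than $N$ are controlled by \eqref{eq:tail2} again. Since $n\leq\delta^{-1/3}$, the total is $O(\delta^{1/6}\log(1/\delta)\,\mm)$. This is $O(\eta\mm)$ for small $\delta$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Let $\Omega(y)\leq1$ be the oscillation of $T_{r_1}\psi$ on $\Theta\cap X_y$. By \eqref{eq:tail3} with $N=1/\delta$, the integral of $\beta^2$ over $\{L>n/\eta\}$ is $O(\eta\mm)$. By \eqref{eq:first},
\[
\sqrt n\int\beta^2\|\nabla\psi\|_y\leq\sqrt{nA}\,\|\beta\|\|\nabla\psi\|\lesssim\mm/\sqrt\Lambda .
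\]
So Lemmas~\ref{lem:chain} and~\ref{lem:jumps} give $\int\beta^2\Omega\lesssim\eta\mm$, once $\Lambda$ is large in terms of $\eta$. Now write
\[
\la\psi-[\psi],u\ra=\int_Y\iint u(x)\bigl(\psi(x)-\psi(x')\bigr)\,dx\,dx' .
\]
Recall that $\psi\geq0$. The pairs with $x\notin\Theta$ contribute at most $\|u\one_{\Theta^c}\|\|\psi\|$. The other pairs with $x'\notin\Theta$ contribute at most $\|\beta\one_{\Theta^c}\|\|\psi\|$. The remaining pairs contribute at most
\[
2\|u\|\|\psi-T_{r_1}\psi\|+\int_\cX u\,\Omega\leq2r_1\|u\|\|\nabla\psi\|+|\{u>0\}|^{1/2}\Bigl(\int\beta^2\Omega\Bigr)^{1/2}.
\]
All these terms are $O(\sqrt\eta\,\mm)$, by \eqref{eq:theta}, \eqref{eq:first} and Lemma~\ref{lem:trunc}.
\end{proof}

\section{Proof of the spectral gap}\label{sec:proof}

Let $\varphi$ and $\psi$ be the functions of Lemma~\ref{lem:phi} and Proposition~\ref{prop:flat}. On the fibre square, a subscript $1$ or $2$ indicates the point at which a function is evaluated. For $\sigma>0$, put
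\[
I(\sigma)=\frac1\sigma\int_{\cX\times_Y\cX}\frac{|E\psi_1-E\psi_2|^2}{(1+|\psi_1-\psi_2|/\sigma)^{3/2}}\;\varphi_1^2\varphi_2^2 .
\]
We bound $I(\sigma)$ from above by an integration by parts, and from below by looking at pairs of nearby points.

\subsection{The upper bound}
The following estimate is modelled on the interaction Morawetz inequalities for dispersive equations \cite{CKSTT04}.

\begin{Lem}\label{lem:upper}
For every $\sigma>0$, we have $I(\sigma)\lesssim_\eta A\delta\mm$.
\end{Lem}

\begin{proof}
Put $\Gamma(s)=\int_0^{s/\sigma}(1+|x|)^{-3/2}dx$, so that $|\Gamma|\leq2$. On the fibre square, pair $\cL(\psi_1-\psi_2)$ with $\Gamma(\psi_1-\psi_2)\varphi_1^2\varphi_2^2$. The term in which the derivative falls on $\Gamma$ is $I(\sigma)$. By symmetry in the two points,
\[
I(\sigma)\lesssim\int|\cL\psi_1|\varphi_1^2\varphi_2^2+\int\bigl(|E\psi_1|+|E\psi_2|\bigr)|E\varphi_1|\varphi_1\varphi_2^2 .
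\]
Since $0\leq\varphi\leq1$ and $\|\varphi\|_y^2\leq A$, the right side is at most
\[
A\|\cL\psi\|\|\varphi\|+2A\|E\psi\|\|E\varphi\| .
\]
By \eqref{eq:second}, $\|E\psi\|^2+\|E\varphi\|^2\lesssim\delta\mm$ and $\|\cL\psi\|^2\lesssim\delta^2\mm/\eta$.
\end{proof}

\subsection{A lower bound in a disc}
\begin{Lem}\label{lem:local}
For every $K\geq1$ there is $\epsilon>0$ with the following property. Let $B\subset\CC$ be the unit disc, let $p\in W^{1,2}(B)$ be real, and let $k\in L^2(B)$. Suppose that
\[
\|\Delta p\|_{L^2(B)}\leq K,\qquad\int b_{1/2}\,\Delta p\geq\frac1K,\qquad\|\bar Dk-2Dp\|_{L^2(B)}\leq\epsilon .
\]
Then
\[
\iint_{B\times B}\frac{|k(z)-k(z')|^2}{(1+|p(z)-p(z')|)^{3/2}}\,dz\,dz'\geq\epsilon .
\]
\end{Lem}

\begin{proof}
Let $B'\subset B$ be a disc of radius $\rho$. Write $\osc_2$ for the root mean square deviation from the mean on $B'$, and $\osc_\infty$ for the oscillation on $B'$. The double integral is at least an absolute constant times
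\begin{equation}\label{eq:disc}
\rho^4(\osc_2k)^2(1+\osc_\infty p)^{-3/2}.
\end{equation}
The Ne\v cas inequality \cite[Chapter I, Corollary 2.1]{GR86} states that a function of mean zero on a disc has $L^2$ norm at most a constant times the $H^{-1}$ norm of its gradient. Since $p$ is real, $Dp$ determines $\nabla p$. By the third hypothesis and scaling,
\begin{equation}\label{eq:necas}
\osc_2p\lesssim\osc_2k+\epsilon .
\end{equation}

Subtracting the Newton potential of $\Delta p$, write $p=h+O(K)$ with $h$ harmonic in $B$. Let $z_0$ be a point which realizes
\[
H=\max_{|z|\leq3/4}\bigl(\tfrac34-|z|\bigr)^9|\nabla h(z)| .
\]
Let $H_0$ be a large absolute multiple of $K$. We distinguish two cases.

\emph{Case 1: $H\leq H_0$.} Take $B'=B(0,1/2)$. Then $\osc_\infty p\lesssim K$. Integrating by parts in the second hypothesis gives $\osc_2p\gtrsim1/K$. For small $\epsilon$, \eqref{eq:necas} bounds \eqref{eq:disc} from below in terms of $K$ only.

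\emph{Case 2: $H>H_0$.} Take $B'=B(z_0,\rho)$ with $2\rho=\frac34-|z_0|$. Put $a=\rho|\nabla h(z_0)|=2^{-9}\rho^{-8}H$. By maximality, $|\nabla h|\leq2^9|\nabla h(z_0)|$ on $B'$. The linear term of $h$ at $z_0$ gives $\osc_2h\geq a/2$. As $a$ is much larger than $K$, we get $a\lesssim\osc_2p$ and $\osc_\infty p\lesssim a$. By \eqref{eq:necas}, $\osc_2k\gtrsim a$. So \eqref{eq:disc} is $\gtrsim\rho^4\sqrt a\gtrsim\sqrt H\geq1$.
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We find many discs on which Lemma~\ref{lem:local} applies, and then compare with Lemma~\ref{lem:upper}.

\medskip\noindent\textbf{Step 1: the flat Laplacian of $\psi$ is correlated with $u$.}
Put
\[
F=\ell^2\Delta\psi=u-\psi-t\cL\psi ,
\]
so that $\|F\|\lesssim\sqrt\mm$. By Proposition~\ref{prop:flat},
\[
\sqrt\mm\,\|u-\psi\|\geq\la u-\psi,u-[u]\ra\geq(1-O(\sqrt\eta))\,\mm .
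\]
By \eqref{eq:first}, $\la u-\psi,\psi\ra\geq0$. Hence
\[
\la F,u\ra\geq\|u-\psi\|^2-t\|E\psi\|\|Eu\|\geq(1-O(\sqrt\eta))\,\mm .
\]
Let $r=\vartheta r_1$, where $0<\vartheta\leq\eta$ is chosen below. Put $F_r=T_{r/2}F$ and $Z=\Theta\cap\{u>0\}$. By \eqref{eq:T}, \eqref{eq:theta} and Lemma~\ref{lem:phi}, both $\|u-T_{r/2}\varphi\|$ and $\|\varphi\one_{Z^c}\|$ are $O(\eta^{1/4}\sqrt\mm)$. Therefore
\[
\int_ZF_r\,\varphi\geq(1-O(\eta^{1/4}))\,\mm .
\]
We now fix $\eta$ so that the right side is at least $\mm/2$. From here on, $\eta$ and $\Lambda$ are absolute constants.

\medskip\noindent\textbf{Step 2: good discs.}
We have $|Z|\lesssim\mm$, $\|F_r\|\lesssim\sqrt\mm$ and $0\leq\varphi\leq1$. So, for a small absolute $c_1>0$, the part of $Z$ where $F_r<c_1$ or $\varphi<c_1$ contributes at most $\mm/4$ to the integral above. By the Cauchy--Schwarz inequality, the set
\[
Z_1=\{z\in Z:F_r(z)\geq c_1,\ \varphi(z)\geq c_1\}
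\]
has measure $\gtrsim\mm$.

For $z\in\Theta$, the disc $B(z,2r)$ is flat and embedded. By \eqref{eq:second} and Lemma~\ref{lem:phi}, the function
\[
F^2+\frac{\ell^2}{\delta}|Q\psi|^2+r_1^2|\nabla\varphi|^2+r_1^4|\Delta\varphi|^2
\]
has integral $O(\mm)$. By Markov's inequality, its mean on $B(z,2r)$ is $O(1)$ for all $z$ in a set $Z_2\subset Z_1$ with $|Z_2|\gtrsim\mm$. None of these constants depends on $\vartheta$.

For $z\in Z_2$, the interior estimate for the Laplacian shows that the oscillation of $\varphi$ on $B(z,r)$ is $O(\vartheta)$. We fix an absolute $\vartheta$ so small that $\varphi\geq c_1/2$ on all these discs.

\medskip\noindent\textbf{Step 3: comparison.}
Put $\sigma=r^2/\ell^2$. Then $r^2$ is an absolute multiple of $A/n$, and $\sigma$ is an absolute multiple of $n^{-2}$. For $z\in Z_2$, define on the unit disc
\[
p(w)=\sigma^{-1}\psi(z+rw),\qquad k(w)=\sigma^{-1}(E\psi)(z+rw).
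\]
Then $\Delta p(w)=F(z+rw)$. So the first two hypotheses of Lemma~\ref{lem:local} hold with an absolute $K$. Moreover $\bar Dk-2Dp=(r/\sigma)(Q\psi)(z+rw)$. The square of its $L^2$ norm is $O(\delta/\sigma)=O(\delta n^2)$, which is as small as we wish by our standing assumption.

Lemma~\ref{lem:local} therefore applies. The integral over $B(z,r)\times B(z,r)$ of the integrand of $I(\sigma)$, including the factor $1/\sigma$, is $\gtrsim r^4\sigma$. Integrate this over $z\in Z_2$. In each fibre, a given pair of points is counted for a set of $z$ of area at most $\pi r^2$. Hence
\[
I(\sigma)\gtrsim r^2\sigma\,|Z_2|\gtrsim\frac{A\mm}{n^3}.
\]
By Lemma~\ref{lem:upper}, $I(\sigma)\lesssim A\delta\mm$. Thus $\delta\gtrsim n^{-3}$, which proves Theorem~\ref{thm:gap}.
\end{proof}

\end{document}
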